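\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\OO}{\mathcal O}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\EE}{\mathcal E}
\newcommand{\GG}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\MM}{\mathfrak M}
\newcommand{\Hur}{\mathbf H}
\newcommand{\bX}{\overline X}
\newcommand{\bD}{\overline D}
\newcommand{\bZ}{\overline Z}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\sub}[1]{\medskip\noindent{\bf #1}}
\makeatletter
\renewcommand{\@seccntformat}[1]{\S\,\csname the#1\endcsname\hspace{0.5em}}
\makeatother

\title{\bf HURWITZ SPACES AND THE MODULI OF MANIFOLDS NEAR THE MIYAOKA--YAU EQUALITY}
\author{Claude}
\date{Autonomous unpublished manuscript}

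\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a compact complex manifold of dimension $n\geq2$ with $K_X$ ample, and let $\delta=(2(n+1)c_2-nK_X^2)\cdot K_X^{n-2}$ be its Miyaoka--Yau defect. When $\delta=0$ the manifold is a ball quotient and is rigid. We determine the deformations for every other value of $\delta$, up to finitely many families. For fixed $n$ and $\delta$, all but finitely many irreducible components of the moduli space are points or are birational to Hurwitz spaces. In the second case the general member is birational to a ramified covering of one fixed fibred variety, and its moduli are the positions of the branch fibres. For surfaces this holds as soon as $K_X^2>168(3c_2-K_X^2)^2$, and the exponent $2$ is optimal. In this range the ramified coverings predicted by Reider therefore exist.
\end{abstract}

\tableofcontents

\section{The main problem and the method}

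This paper is about deformations of manifolds whose Chern numbers are close to those of a ball quotient. Let $X$ be a compact complex manifold of dimension $n\geq2$ with ample canonical divisor $K$. Its {\it defect} is the integer
$$
\delta=\big(2(n+1)c_2(X)-nK^2\big)\cdot K^{n-2}.
$$
By Yau's theorem, \cite{Y}, we have $\delta\geq0$, with equality exactly for quotients of the ball. These are rigid by Calabi and Vesentini, \cite{CV}. We ask how $X$ can deform when $\delta$ is fixed and the volume $K^n$ is large. For a surface $\delta=2(3c_2-K^2)$, so the question concerns the surfaces far along a line parallel to the Bogomolov--Miyaoka--Yau line.

\sub{1.1. Earlier work.} Catanese, \cite{Ca}, bounded the number of moduli of a surface linearly in its Chern numbers. Reider, \cite{R1}, proved that $h^1(\Theta_X)\leq9(3c_2-K^2)$ when $c_2/K^2\leq3/8$.

In \cite{R2} he used Bridgeland stability to attach to $H^1(\Theta_X)$ exact sequences which look like the differential of a ramified covering, or of a map to a threefold. His {\it Meta-principle}, \cite[\S8]{R2}, predicts that they come from actual maps, and that in the first case $X$ deforms only by moving the ramification. He also proposed to study surfaces one line $3c_2-K^2=d$ at a time. Far along such a line he obtained a fibration, provided that the threefold part of $H^1(\Theta_X)$ has dimension at least two, \cite[\S9]{R2}. The maps of the Meta-principle are not constructed there.

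More recently, the Bridgeland stability of the cotangent bundle was studied in \cite{CLSY}. The slope stability of extensions defined by Kodaira--Spencer classes was studied in \cite{KS}.

\sub{1.2. Hurwitz spaces.} A {\it fibration} will always be a morphism with connected fibres onto a smooth projective curve. Fix a smooth projective $n$-fold $Y$, a fibration $\varphi:Y\to\Gamma$, a simple normal crossing divisor $\Delta\subset Y$, and a nonempty Zariski open set $\Gamma^\circ\subset\Gamma$ over which $Y$ and all strata of $\Delta$ are smooth. Then
$$
Y^\circ=\varphi^{-1}(\Gamma^\circ)\setminus\Delta
$$
is a topological fibre bundle over $\Gamma^\circ$.

Consider the isomorphism classes of pairs formed by a set $\Lambda\subset\Gamma^\circ$ of $r$ points and a connected \'etale covering of $Y^\circ\setminus\varphi^{-1}(\Lambda)$ of a given degree. They form a finite \'etale covering of the space of configurations of $r$ points of $\Gamma^\circ$. We call its connected components {\it Hurwitz spaces}. They are smooth varieties of dimension $r$. Each of their points determines a normal finite covering of $Y$.

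Let $\MM_n$ be the coarse moduli space of canonically polarized manifolds of dimension $n$, \cite{V}, with its reduced structure. We call $X$ {\it rigid} if it is an isolated point of $\MM_n$.

\begin{defi}
An irreducible component $M$ of $\MM_n$ is a {\it Hurwitz component} if there is a Hurwitz space $\Hur$ whose coverings are of general type and for which passing to the canonical model gives a birational map $\Hur\dashrightarrow M$.
\end{defi}

\sub{1.3. The results.}

\begin{thm}\label{main}
For all integers $n\geq2$ and $\delta\geq0$ there is a number $v(n,\delta)$ with the following property. Let $M$ be an irreducible component of $\MM_n$ of dimension $m\geq1$ whose members have defect $\delta$ and volume $K^n>v(n,\delta)$. Then:

1) $M$ is a Hurwitz component;

2) every $X$ in $M$ has a fibration whose general fibre $F$ satisfies
$$
m\,K_F^{n-1}\leq\delta.
$$
\end{thm}

Thus the general member of $M$ is birational to a covering of a variety $Y$ which depends only on $M$. The covering is branched along a fixed divisor and along $m$ fibres of $Y\to\Gamma$. These fibres move independently, and their positions account for all the moduli.

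Canonically polarized manifolds of given dimension and bounded volume form a bounded family. So we obtain the following extension of the rigidity of ball quotients.

\begin{cor}
For fixed $n$ and $\delta$, all but finitely many components of $\MM_n$ of defect $\delta$ are points or Hurwitz components. A manifold of defect $\delta$ with $K^n>v(n,\delta)$ which has no fibration is rigid.
\end{cor}

For surfaces we determine the order of growth of the threshold.

\begin{thm}\label{surf}
For $n=2$ the conclusions of Theorem \ref{main} hold whenever
$$
K^2>168\,(3c_2-K^2)^2.
$$
They do not hold under any condition $K^2>C(3c_2-K^2)^a$ with $a<2$.
\end{thm}

Up to the constant, this is the range considered in \cite[\S9]{R2}. In it the coverings of the Meta-principle exist and account for the whole reduced moduli space. We also show that the threefold alternative never arises for $c_2/K^2<3/8$, see Remark \ref{nothree}. We do not construct coverings in all of that larger range, and we do not claim that $Y$ is of general type. Our rigidity statements do not assert that $H^1(\Theta_X)$ vanishes.

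\sub{1.4. The idea of the proof and the plan of the paper.} In \S2 we combine Reider's extension construction with Simpson's Higgs bundle $\Omega_X\oplus\OO_X$. It follows that each vector field on $M$ lifts to a rational vector field $V$ on the family, with poles on a divisor $D$ of degree at most $\delta/2$. As in \cite{R2}, the Hodge index theorem then restricts the intersection form on the components of $D$.

The main work is in \S3, where we prove that $D$ lies in the fibres of a fibration. On a suitable log canonical model the components of $D$ carry no logarithmic vector fields. This forces $V$ to be transverse to one of them. We can then solve the equation $V(h)=1$ formally along that component, and the principal parts of the powers of $1/h$ produce the fibration.

In \S4 the flow of $V$ identifies fibres in different members of the family. This gives the fixed variety $Y$ and Theorem \ref{main}. The bound for surfaces is proved in \S5. The examples of \S6 show that Hurwitz components occur and that the exponent is optimal.

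\section{Extensions of the cotangent bundle}

\sub{2.1. Notation and standard facts.} For divisors on $X$ set
$$
\deg A=A\cdot K^{n-1},\qquad q(A,A')=A\cdot A'\cdot K^{n-2},\qquad q(A)=q(A,A).
$$
The Hodge index theorem gives
\begin{equation}\label{hodge}
q(A)\,K^n\leq(\deg A)^2.
\end{equation}
Distinct prime divisors have $q(C,C')\geq0$, with equality exactly when they are disjoint. For a fibration, Zariski's lemma says that $q$ is negative semidefinite on vertical divisors. It is negative definite on the span of any set of vertical prime divisors whose union contains no whole fibre.

Put $\epsilon=\delta/K^n$. Then
\begin{equation}\label{ch2}
\frac{2ch_2(\Omega_X)\cdot K^{n-2}}{K^n}=\frac{1-\epsilon}{n+1},
\qquad\text{and this exceeds }\ \frac{n-1}{n^2}\ \text{ if }K^n>n^2\delta.
\end{equation}
The bundle $\Omega_X$ is $K$-semistable, since $X$ has a K\"ahler--Einstein metric. We also use Bogomolov's inequality for Higgs sheaves, \cite{Si}, \cite{La}: a $K$-stable torsion free Higgs sheaf $\HH$ satisfies
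$$
2\,rk(\HH)\,ch_2(\HH)\cdot K^{n-2}\leq q(c_1(\HH)).
$$

\sub{2.2. Every extension splits with small poles.}

\begin{pro}\label{split}
Assume $K^n>n^2\delta$. Let $W$ be a finite dimensional vector space and let
$$
0\longrightarrow W\otimes\OO_X\longrightarrow\EE\longrightarrow\Omega_X\longrightarrow0
$$
be an extension. There are an effective divisor $D$ with $\deg D\leq\delta$ and a morphism $\EE\to W\otimes\OO_X(D)$ extending the natural inclusion of $W\otimes\OO_X$. If $K^n>n^2\delta^2$, then $\deg D\leq\delta/2$.
\end{pro}

\begin{proof}
In this proof degrees of sheaves are divided by $K^n$, so that $\Omega_X$ has degree $1$. By semistability, a subsheaf of $\EE$ whose image in $\Omega_X$ has rank $\rho$ has degree at most $\rho/n$.

Give $\HH=\EE\oplus\OO_X$ the Higgs field which is zero on $\OO_X$ and is the projection $\EE\to\OO_X\otimes\Omega_X$ on $\EE$. Filter $\HH$ by Higgs subsheaves with stable torsion free quotients $\HH_1,\HH_2,\ldots$, of degrees $a_i$ and slopes $\mu_1\geq\mu_2\geq\cdots$. Every quotient sheaf of $\HH$ has nonnegative degree, so all $a_i\geq0$. Also $\sum a_i=1$. Bogomolov's inequality, \eqref{hodge} and \eqref{ch2} give
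\begin{equation}\label{slopes}
\frac{n-1}{n^2}<\frac{1-\epsilon}{n+1}\leq\sum a_i\mu_i\leq\mu_1.
\end{equation}

As $\mu_1>0$, the Higgs field is nonzero on $\HH_1$. So $\HH_1$ meets the summand $\OO_X$ nontrivially and, being saturated, contains it. Thus $\HH_1=\GG\oplus\OO_X$ with $\GG\subset\EE$. Let $s$ be the rank of $\GG$ and $\rho\leq s$ the rank of its image in $\Omega_X$. Then
$$
\mu_1\leq\frac{\rho}{n(s+1)}.
$$
This is at most $(n-1)/n^2$ if $\rho<n$. It is at most $1/(n+2)\leq(n-1)/n^2$ if $\rho=n<s$. Hence $\rho=s=n$.

So $\GG\to\Omega_X$ is injective. Let $D$ be the divisor of its determinant. At the generic point, $\GG$ is a complement to $W\otimes\OO_X$. By Cramer's rule the projection along $\GG$ has poles bounded by $D$, and it is the required morphism.

Put $x=\deg D/K^n$. Then $\mu_1=(1-x)/(n+1)$, so \eqref{slopes} gives $x\leq\epsilon$. Since $\sum_{i\geq2}a_i=x$, it also gives
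$$
1-\epsilon\leq(1-x)^2+(n+1)x^2.
$$
Therefore $2\deg D\leq\delta+(n+2)\delta^2/K^n$. If $K^n>n^2\delta^2$, the last term is less than $1$, and the other two terms are integers.
\end{proof}

\begin{rem}\label{nothree}
For $n=2$ the hypothesis $K^2>4\delta$ is exactly $c_2/K^2<3/8$. The sheaf $\GG$ then has normalized slope greater than $3/8$, while subsheaves of $\EE$ of rank at least $3$ have slope at most $1/3$. So the maximal destabilizing subsheaf of $\EE$ never has rank $3$. For $W=H^1(\Theta_X)^*$ this excludes the threefold alternative of \cite{R2}, and it shows that $D$ annihilates all of $H^1(\Theta_X)$.
\end{rem}

\sub{2.3. The generic member of a component.} From here to the end of \S5 we fix a component $M$ of dimension $m\geq1$ with
\begin{equation}\label{standing}
K^n>n^2\delta^2.
\end{equation}
Choose a smooth family $\mathcal X\to T$ over a smooth variety for which $T\to M$ is dominant and generically finite. Let $k$ be an algebraic closure of $\CC(T)$. From now on $X$ denotes the geometric generic fibre, a variety over $k$, and $X_t$ denotes a closed fibre.

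The field $k$ is isomorphic to $\CC$, so algebraic results over $\CC$ apply to $X$. Any finite set of objects defined over $k$ spreads out over $T$, after shrinking $T$ and passing to a finite covering. We do this without further mention.

The sheaf of differentials of $X$ over $\CC$ is an extension
$$
0\longrightarrow\Omega_{k/\CC}\otimes\OO_X\longrightarrow\Omega_{X/\CC}\longrightarrow\Omega_{X/k}\longrightarrow0.
$$
Proposition \ref{split} therefore gives the following.

\begin{cor}\label{lift}
There is an effective divisor $D$ on $X$ with $\deg D\leq\delta/2$ such that each $\partial\in Der_\CC(k)$ extends to a derivation $V_\partial$ of $k(X)$, depending $k$-linearly on $\partial$, with $V_\partial(\OO_X)\subset\OO_X(D)$.
\end{cor}

We replace $D$ by the smallest divisor which bounds the poles of all the $V_\partial$. We fix a general $\partial$ and write $V=V_\partial$. Then $D$ is the polar divisor of $V$.

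\begin{lem}\label{noreg}
The derivation $V$ is not regular on any projective variety birational to $X$. In particular, if $\ell K$ is very ample, no finite dimensional space of rational $\ell$-canonical forms containing $H^0(X,\ell K)$ is stable under the Lie derivative along $V$.
\end{lem}

\begin{proof}
A regular derivation spreads out to a vector field on a projective family over $T$ which lifts the nonzero field $\partial$. Its flow identifies the fibres over an integral curve of $\partial$. Birational canonically polarized manifolds are isomorphic, so this contradicts the generic finiteness of $T\to M$.

If $R$ were a stable space as in the statement, $V$ would be a derivation of degree zero of the graded algebra generated by $R$. It would then be regular on the $Proj$ of that algebra, which is birational to $X$.
\end{proof}

\begin{lem}\label{semidef}
There is a number $v(n,\delta)\geq n^2\delta^2$ such that, if $K^n>v(n,\delta)$, then
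\begin{equation}\label{SD}
\text{$q$ is negative semidefinite on the span of the components of $D$.}
\end{equation}
\end{lem}

\begin{proof}
The number of components $C_i$ of $D$ and their degrees are at most $\delta$. By \cite{Siu1} there is $\ell=\ell(n)$ with $\ell K$ very ample. On a surface cut out by $n-2$ general members of $|\ell K|$, the trace of $C_i$ is an integral curve. Adjunction gives
$$
\ell^{n-2}\big(q(C_i)+(1+(n-2)\ell)\deg C_i\big)\geq-2.
$$
So $q(C_i)$ is bounded below in terms of $n$ and $\delta$. By \eqref{hodge}, both $q(C_i)$ and $q(C_i+C_j)$ are bounded above. Also $q(C_i,C_j)\geq0$ for $i\neq j$. Hence the matrix $(q(C_i,C_j))$ belongs to a finite list depending only on $n$ and $\delta$.

For each matrix of the list which is not negative semidefinite, fix an integral vector $(b_i)$ of positive square. If that matrix occurs, then \eqref{hodge}, applied to $\sum b_iC_i$, gives $K^n\leq\delta^2\max b_i^2$.
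\end{proof}

\section{The polar divisor lies in the fibres of a fibration}

\begin{thm}\label{fibration}
If \eqref{SD} holds, there is a fibration $f:X\to B$ such that $D$ is contained in fibres of $f$.
\end{thm}

The proof occupies the whole section. We begin with a local construction, which is used again in \S5.

\sub{3.1. The leading coefficient of $V$.} Let $(\bX,\bD)$ be a log canonical pair with $\bX$ birational to $X$ and $\bD$ reduced. Assume that $\bX$ is klt for some boundary and that, near $\bD$, all poles of $V$ lie on $\bD$.

Outside a subset of codimension $3$ the variety $\bX$ has quotient singularities, \cite[Proposition 9.3]{GKKP}. Enlarging that subset, we cover the rest by smooth orbifold charts, \'etale in codimension one, on which $\bD$ is empty or is given by $x_1=0$ or by $x_1x_2=0$. We call the locus $x_1=x_2=0$ in the last case a {\it node}.

Let $C$ be a component of $\bD$ with local equation $x$. Let $e_C\geq0$ be the least integer such that $x^{e_C}V$ is regular and preserves the ideal $(x)$ at the generic point of $C$. Set
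$$
N=\sum e_CC.
$$
On a chart with \'etale coordinates $x_1,\ldots,x_n$ as above, let $\tilde\partial$ be the extension of $\partial$ which kills the $x_i$. Then $V-\tilde\partial$ is a section of $\Theta(-\log\bD)(N)$. A change of coordinates changes $\tilde\partial$ by a section of $\Theta(-\log\bD)$. So on the union of the components with $e_C\geq1$ we get a well defined section $w$ of the restriction of $\Theta(-\log\bD)(N)$. It is nonzero on each of these components.

On a branch $C=\{x=0\}$ we have the exact sequence
$$
0\longrightarrow\OO_C\cdot x\partial_x\longrightarrow\Theta(-\log\bD)|_C\longrightarrow\Theta_C(-\log(\text{nodes}))\longrightarrow0.
$$
We call $C$ {\it tangent} if $w$ has nonzero image in the last term twisted by $N$. Otherwise we call $C$ {\it transverse}. In that case
\begin{equation}\label{lambda}
w|_C=\lambda\,x\partial_x
\end{equation}
for a nonzero section $\lambda$ of the orbifold line bundle $\OO(N)|_C$. This is a logarithmic version of Reider's division of the components into two types, \cite[7.2.1]{R2}.

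\sub{3.2. The nef part of $D$.} Let $D=P+N_\sigma(D)$ be the divisorial Zariski decomposition, \cite[Chapter III]{N}. We have $0\leq P\leq D$. For each prime divisor $C$, the class of $P$ is a limit of effective $\QQ$-divisors not containing $C$. Hence $q(P,C)\geq0$.

By \eqref{SD} it follows that $q(P)=0$, and then that $q(P,C)=0$ for every component $C$ of $D$. In particular $D_0=Supp(P)$ is a union of connected components of $D$. Let $D_1$ be the part of $D$ disjoint from $D_0$.

For $C\subset D_0$, the class $P\cdot C$ is a limit of effective cycles whose degrees tend to zero. So its product with any $n-2$ ample classes vanishes. These are rational linear conditions on the coefficients of $P$. They therefore hold for some effective integral divisor $Z$ with support $D_0$. By \cite[Theorem 9.6.3]{Kl},
\begin{equation}\label{Ztriv}
Z|_C\equiv0\qquad\text{for every component $C$ of $D_0$.}
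\end{equation}
In particular $Z$ is nef.

Since $D_1\leq N_\sigma(D)$ and $N_\sigma$ is subadditive, we have $N_\sigma(D_1)=D_1$. By \cite[V.1.12]{N}, the dimensions $h^0(\ell K+jD_1)$ are bounded as $j\to\infty$. That is,
\begin{equation}\label{finite}
\dim H^0(X\setminus D_1,\,\ell K+A)<\infty
\end{equation}
for $A=0$. The same result gives \eqref{finite} for any divisor $A$, because $\ell K+A$ is dominated by an ample divisor. Lemma \ref{noreg} now shows that $D_0$ is not empty.

\sub{3.3. A log canonical model.}

\begin{lem}\label{model}
There is a projective log canonical pair $(\bX,\bD)$, with $\bD$ reduced and $\bX$ klt for some boundary, such that:

1) $\bX\setminus\bD=X\setminus D_0$;

2) $\bD$ is the support of an effective $\QQ$-Cartier divisor $\bZ$ which is numerically trivial on $\bD$;

3) $K_{\bX}+\bD$ is ample.
\end{lem}

\begin{proof}
Let $\sigma:X'\to X$ be a log resolution of $D_0$ which is an isomorphism over $X\setminus D_0$. Let $D'$ be the reduced preimage of $D_0$. For small rational $\eta>0$ the pair $(X',D'-\eta\sigma^*Z)$ is klt. Its log canonical divisor is the sum of $\sigma^*K$ and an effective divisor supported on $D'$. So it is big, and its augmented base locus lies in $D'$.

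By \cite{BCHM} a minimal model program, followed by a birational morphism, leads to the log canonical model $\bX$ of this pair. Each of these steps contracts only curves in the transform of $D'$. By \eqref{Ztriv} and induction, the transform of $\sigma^*Z$ has degree zero on such curves. So it descends at each step, by the base point free theorem.

We obtain a nef $\QQ$-Cartier divisor $\bZ$ on $\bX$ which has the same pull back as $Z$ on a common resolution. Let $\bD$ be its support. This gives 1) and 2). Adding $\eta\sigma^*Z$ and $\eta\bZ$ to the two boundaries shows that the discrepancies of $(\bX,\bD)$ are at least those of $(X',D')$. So the pair is log canonical. Finally, $K_{\bX}+\bD$ is the sum of an ample divisor and $\eta\bZ$.
\end{proof}

We apply 3.1 to this pair, and claim that $N\neq0$. Otherwise $V$ preserves the space
$$
R=H^0\big(\bX\setminus D_1,\,\ell(K_{\bX}+\bD)\big)
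$$
for $\ell$ large and divisible. This space contains $H^0(X,\ell K)$. Since the pair is log canonical, $R$ is contained in $H^0(X\setminus D_1,\ell(K+D_0))$, which is finite dimensional by \eqref{finite}. This contradicts Lemma \ref{noreg}.

\sub{3.4. A transverse component.} Let $c>0$ be the least number with $N\leq c\bZ$. Call a component of $\bD$ {\it maximal} if it does not occur in $c\bZ-N$. Maximal components exist, and they have $e_C\geq1$.

\begin{lem}\label{transverse}
A maximal component $S$ is transverse, and the section $\lambda$ of \eqref{lambda} has no zeros in codimension one on $S$. Moreover $S$ contains no node and is a connected component of $\bD$.
\end{lem}

\begin{proof}
We measure degrees on the normalization $S^\nu$ with the ample divisor
$$
(K_{\bX}+\bD)|_{S^\nu}=K_{S^\nu}+\mathrm{Diff}.
$$
The divisor $\bZ$ has degree zero on $S$, and $c\bZ-N$ is effective and does not contain $S$. So $N$ has degree at most zero on $S$. If equality holds, every branch of $\bD$ which meets $S$ in a node is maximal.

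The pair $(S^\nu,\mathrm{Diff})$ is log canonical by adjunction. The different has coefficient $1$ at the nodes, and $1-1/r$ at the other divisors along which the charts ramify to order $r$. So the sheaves $\Theta_S(-\log(\text{nodes}))$ on the charts form the orbifold tangent sheaf of this pair.

Guenancia and Taji proved that the orbifold tangent sheaf of a projective log canonical pair with nef log canonical divisor is semistable with respect to that divisor, \cite{GT}. Here its slope is negative. If $S$ were tangent, $w$ would give it a subsheaf of rank one and nonnegative degree. Hence $S$ is transverse.

Now $\lambda$ is a nonzero section of an orbifold line bundle of degree at most zero. So the degree is zero and $\lambda$ has no zeros in codimension one.

Suppose that $S=\{x_1=0\}$ meets a branch $C=\{x_2=0\}$ in a node. Then $C$ is maximal, and hence transverse. At the generic point of the node, $w$ is both a nonzero multiple of $x_1\partial_{x_1}$ and a multiple of $x_2\partial_{x_2}$. This is impossible, because these two fields are part of a basis of $\Theta(-\log\bD)$.

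Finally, $\bD$ supports a Cartier divisor on the Cohen--Macaulay variety $\bX$, so it is locally connected in codimension one. As $S$ has no nodes, it meets no other component.
\end{proof}

\sub{3.5. Proof of Theorem \ref{fibration}.} Take a maximal component $S$ and put $e=e_S$. Remove the zeros of $\lambda$, which have codimension at least $3$ in $\bX$. On a chart where $S=\{x=0\}$, transversality means that $u=x^{e-1}V$ is a regular derivation and that $u(x)$ is a unit along $S$.

Let $\widehat\OO$ be the completion along $S$. For $j\geq1$ the map
$$
x^j\widehat\OO/x^{j+1}\widehat\OO\longrightarrow x^{j-1}\widehat\OO/x^j\widehat\OO
$$
induced by $u$ sends $ax^j$ to $j\,u(x)\,a\,x^{j-1}$, and is bijective. Hence $u:x\widehat\OO\to\widehat\OO$ is bijective. So there is a unique $h\in x\widehat\OO$ with $u(h)=x^{e-1}$, that is,
$$
V(h)=1.
$$
It is a unit times $x^e$. By uniqueness these solutions are invariant under the groups of the charts and agree on overlaps.

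The principal parts of $h^{-1},\ldots,h^{-j}$ are thus $j$ linearly independent sections of $\OO_{\bX}(jeS)/\OO_{\bX}$, defined outside a subset of codimension $2$ of $S$. The divisor $S$ is $\QQ$-Cartier, being a connected component of the support of $\bZ$. Hence $\OO_{\bX}(jeS)$ and $\OO_{\bX}$ are Cohen--Macaulay, \cite[Corollary 5.25]{KM}. Their quotient is Cohen--Macaulay of dimension $n-1$, so our sections extend over all of $S$.

For $j>h^1(\OO_{\bX})$ some nonzero linear combination of them is the principal part of a rational function $\psi$ with poles only on $S$. The divisor of zeros of $\psi$ is numerically trivial on $S$ and does not contain $S$. So it is disjoint from $S$, and $\psi$ is a morphism $\bX\to\mathbb P^1$ whose fibre at infinity is supported on $S$.

The other connected components of $\bD$, and those of $D_1$, are complete and disjoint from $S$. So $\psi$ is constant on each of them. The general level sets of $\psi$ are therefore pairwise disjoint complete divisors contained in $X\setminus D$. Hence $\psi$ is also a morphism on $X$, and its Stein factorization is the required fibration. \qed

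\section{The fixed variety and the Hurwitz space}

In this section we assume \eqref{SD}. Let $f:X\to B$ be the fibration of Theorem \ref{fibration} and $F$ its general fibre. It is canonically polarized, and $\deg F=K_F^{n-1}$.

\sub{4.1. The fibres vary.} For surfaces the next argument appears in \cite[\S9]{R2}.

\begin{lem}\label{noniso}
The fibration $f$ is not isotrivial.
\end{lem}

\begin{proof}
Otherwise the sequence $0\to f^*\Omega_B\to\Omega_X\to\Omega_{X/B}\to0$ splits over a dense open subset of $B$. A complement to $f^*\Omega_B$ extends to a saturated subsheaf $\GG\subset\Omega_X$ of rank $n-1$ with $\GG|_F\cong\Omega_F$. The class $L=c_1(\Omega_X/\GG)$ is represented by a vertical divisor, so $q(L)\leq0$. By semistability, $\deg L\geq K^n/n$.

Let $\Sigma\subset X$ be a surface cut out by general members of $|\ell K|$, with $\ell$ large. By the Mehta--Ramanathan theorem for $\Omega_F$, the sheaf $\GG$ is semistable on the general fibre of $f|_\Sigma$. Then $\GG|_\Sigma$ satisfies Bogomolov's inequality. Indeed, a violation would give a subsheaf whose difference of normalized first Chern classes with $\GG|_\Sigma$ lies in the positive cone, \cite[Theorem 7.3.3]{HL}. Such a subsheaf would destabilize on the fibres. Therefore
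$$
2ch_2(\Omega_X)\cdot K^{n-2}\leq\frac{q(K-L)}{n-1}+q(L)\leq\frac{n-2}{n(n-1)}K^n<\frac{n-1}{n^2}K^n.
$$
This contradicts \eqref{ch2}.
\end{proof}

\sub{4.2. The variety $Y$.} Each $V_\partial$ is regular on the generic fibre of $f$. So it preserves $k(B)$, the ring of regular functions on that fibre, and its restriction to $k(B)$ has zero Kodaira--Spencer class. These restrictions span an $m$-dimensional subspace of the $(m+1)$-dimensional $k(B)$-vector space $Der_\CC(k(B))$.

Spread $f$ out to $\mathcal X\to\mathcal B\to T$. By the above, the classifying map $\mathcal B\dashrightarrow\MM_{n-1}$ has rank at most one. By Lemma \ref{noniso} its image is a curve, and it is dominated by each general $B_t$. Let $\Gamma$ be the smooth projective model of this curve. Let $F_\gamma$ be the manifold corresponding to a general $\gamma\in\Gamma$.

Pairs formed by a canonically polarized $(n-1)$-fold and a point on it have a coarse moduli space, \cite{KeM}. Its fibre over $[F]\in\MM_{n-1}$ is $F/Aut(F)$. Let $Y$ be a smooth projective model of the image of $\mathcal X$ in this space, with a morphism $\varphi:Y\to\Gamma$. It is defined over $\CC$, and we have a dominant, generically finite map
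$$
\pi:X\dashrightarrow Y_k.
$$
The local flow of $V$ carries general fibres isomorphically to fibres. So it commutes with the map $\mathcal X\dashrightarrow Y$.

Over a general $\gamma$ the map $X_t\dashrightarrow Y$ is a disjoint union of copies of the quotient map $F_\gamma\dashrightarrow Y_\gamma$. Hence the horizontal part $\Delta$ of the branch divisor of the normalization of $Y$ in $\CC(X_t)$ does not depend on $t$. We blow up $Y$ and replace $\Delta$ by its total transform to make it a simple normal crossing divisor.

Choose $\Gamma^\circ$ as in 1.2, and remove from it the points under those branch fibres which do not depend on $t$. By purity of the branch locus, the normalization of $Y_k^\circ$ in $k(X)$ is branched exactly along the fibres over certain points
$$
\gamma_1,\ldots,\gamma_r\in\Gamma^\circ(k)\setminus\Gamma^\circ(\CC).
$$

\begin{lem}\label{count}
We have $r\,K_F^{n-1}\leq\delta$.
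\end{lem}

\begin{proof}
Let $z\in\CC(\Gamma)$ be nonconstant. Since $\partial$ is general, $\partial(z(\gamma_i))\neq0$ for all $i$. We claim that, for each $i$, some fibre of $f$ lying over $\gamma_i$ is contained in the support of $D$.

Suppose not. Take an affine neighbourhood $\Gamma'\subset\Gamma_k$ of $\gamma_i$ which contains no other point of the image of $D$. Let $X'\subset X$ be its preimage. For $\ell K$ very ample put
$$
R=H^0(X'\setminus D,\,\ell K).
$$
Let $E$ be the polar divisor in $X'$ of a nonzero element of $R$. Intersecting the divisor of that element with $E$ gives $-q(E)\leq\ell\deg E$. By Zariski's lemma $q$ is negative definite on the components of $D\cap X'$, so $E$ is bounded. Hence $R$ is a finite $\OO(\Gamma')$-module.

Both $R$ and $\OO(\Gamma')$ are stable under $V$. The graded algebra generated by $R$ therefore defines a model $X^+$ of $X$, projective over $\Gamma'$, on which $V$ is regular.

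Spread $X^+$ out, and take a general $t$ and a small disc $U$ around $\gamma_i(t)$. For $t'$ near $t$ on an integral curve of $\partial$, the flow of $V$ identifies the parts of $X_t^+$ and $X_{t'}^+$ over $U$, compatibly with the maps to $Y$. So the two normal coverings of $\varphi^{-1}(U)$ are isomorphic and have the same branch locus. This contradicts the fact that $\gamma_i$ moves, and proves the claim.

Let $C$ be a component, of multiplicity $\mu$, of a fibre given by the claim. For $g=z-z(\gamma_i)$ the function
$$
V(g)/g=-\partial(z(\gamma_i))/g
$$
has a pole of order at least $\mu$ along $C$. On the other hand, any logarithmic derivative along $V$ has a pole of order at most $mult_C(D)+1\leq2\,mult_C(D)$. So the sum of our $r$ fibres is at most $2D$, and $r\deg F\leq2\deg D\leq\delta$.
\end{proof}

\sub{4.3. Moving the branch fibres.} The coverings $X_t\dashrightarrow Y$ define a morphism from $T$ to a Hurwitz space $\Hur$ of dimension $r$.

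\begin{pro}\label{hurwitz}
Passing to canonical models gives a birational map $\Hur\dashrightarrow M$. In particular $r=m$.
\end{pro}

\begin{proof}
Marking a point of the \'etale covering removes its automorphisms. So after a smooth surjective base change of $\Hur$, the Riemann existence theorem puts the normal coverings of $Y$ in an algebraic family.

The moving branch fibres are smooth, disjoint, and transverse to all strata of $\Delta$. The rest of the branch locus is fixed. Hence near each of its points the family is analytically a product, and a functorial resolution makes it a smooth projective family.

By the invariance of plurigenera, \cite{Siu2}, all its members are of general type. Their canonical models are the fibres of the relative canonical model, \cite{BCHM}, which is flat. They are smooth over an open subset $\Hur^\circ$ containing the image of $T$. We obtain a morphism $\Hur^\circ\to\MM_n$. Its image is irreducible and contains a dense subset of the component $M$. So it is a dominant morphism to $M$. Thus $r\geq m\geq1$, and Lemma \ref{count} gives $K_F^{n-1}\leq\delta$.

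It remains to prove that $\Hur^\circ\to M$ is injective. Let $X_\xi$ be the manifold attached to $\xi\in\Hur^\circ$, with its map $\pi_\xi:X_\xi\dashrightarrow Y$. For fixed $\gamma$, the restriction of the covering to $Y_\gamma^\circ$ is locally constant on the connected open subset of $\Hur$ where $\gamma\notin\Lambda$. So for general $\gamma$ it is a union of copies of $F_\gamma\dashrightarrow Y_\gamma$.

It follows that the Stein factorization of $\varphi\circ\pi_\xi$ is a pencil on $X_\xi$ whose general members are birational to the $F_\gamma$, and that $\pi_\xi$ is the classifying map of this pencil. On a resolution of the base locus, the canonical divisor of a general member is the pull back of $K$ plus an effective divisor. So the members have degree at most $vol(F_\gamma)\leq\delta$.

There is only one pencil on $X_\xi$ with irreducible general member of degree at most $\delta$. Indeed, let $F_1$ and $F_2$ be general members of two such pencils. The integers $q(F_1)$, $q(F_2)$, $q(F_1,F_2)$ are nonnegative. By \eqref{hodge} and \eqref{standing},
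$$
q(F_1+F_2)\leq4\delta^2/K^n<1.
$$
So $F_1$ and $F_2$ are disjoint, and the pencils coincide.

Thus $X_\xi$ determines $\pi_\xi$. It also determines $\Lambda$, because the covering is really branched over each point of $\Lambda$. This last property holds on the image of $T$ and is locally constant on $\Hur$.
\end{proof}

\sub{4.4. Proof of Theorem \ref{main}.} Take $v(n,\delta)$ from Lemma \ref{semidef}, so that \eqref{standing} and \eqref{SD} hold. Only these two conditions are used below.

Part 1) is Proposition \ref{hurwitz}. Together with Lemma \ref{count} it gives part 2) for the general member of $M$.

An arbitrary member $X_0$ of $M$ is a specialization of general ones. By the properness of relative Chow varieties, $X_0$ is covered by prime divisors of degree at most $\delta/m$. Infinitely many of them have the same class. Two of these satisfy
$$
0\leq q(C,C')=q(C)\leq\delta^2/K^n<1,
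$$
so they are disjoint. Three or more pairwise disjoint connected divisors with proportional classes are rational multiples of fibres of one fibration, \cite[Theorem 2.1]{To}. All but finitely many of ours are then smooth fibres, and they have $K_F^{n-1}\leq\delta/m$. \qed

\section{Surfaces far along a line $3c_2-K^2=d$}

Let $n=2$ and $d=3c_2-K^2=\delta/2$, and assume $K^2>168d^2$. Then \eqref{standing} holds, and $K\cdot D\leq d$. By 4.4, the first assertion of Theorem \ref{surf} will follow once we prove \eqref{SD}.

Let $\sigma:X'\to X$ be a log resolution of $D$ which is an isomorphism outside $D$. Let $D'$ be the union of the curves of $X'$ along which $V$ has a pole. Let $N'=\sum e_CC$ be the divisor of 3.1 for $(X',D')$. Its support is $D'$, and $\sigma_*N'\leq2D$. We compute its Zariski decomposition by contracting chains, as in the theories of open surfaces and of foliated surfaces.

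\begin{lem}\label{zariski}
There is a nonzero nef $\QQ$-divisor $P$ with $0\leq P\leq N'$ for which one of the following holds:

a) $P^2\geq1/42$;

b) $P\cdot C=0$ for all $C\subset D'$, and every nonzero coefficient of $P$ is at least $1/6$.
\end{lem}

\begin{proof}
Consider projective dlt pairs $(\bX,\bD)$ obtained from $(X',D')$ by contracting components of $D'$, and let $N$ be the image of $N'$. We require that
\begin{equation}\label{cartier}
N-K_{\bX}-\bD\ \text{ is Cartier at every point of }\bD.
\end{equation}
The pair $(X',D')$ is one of them.

A component $C$ of $\bD$ is smooth, say of genus $g$. It contains $\nu$ nodes, which are smooth points of $\bX$, and cyclic quotient points of some orders $r_i$; see \cite[Chapter 4]{KM}. Adjunction reads
$$
(K_{\bX}+\bD)\cdot C=2g-2+\nu+\sum(1-1/r_i).
$$
If $C$ is tangent, the number $z=(N-K_{\bX}-\bD)\cdot C$ counts the zeros of the tangential part of $w$. It is nonnegative, and it is an integer by \eqref{cartier}. If $C$ is transverse, $N\cdot C$ counts the zeros of $\lambda$. By \eqref{cartier} the order of $\lambda$ at the $i$-th quotient point is congruent to $1-1/r_i$ modulo $\mathbb Z$. In both cases
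\begin{equation}\label{42}
N\cdot C=a+\sum(1-1/r_i),\qquad a\in\mathbb Z,\quad a\geq-2,
\end{equation}
and $a\geq0$ in the transverse case.

Suppose $N\cdot C<0$. Then $C^2<0$, the curve $C$ is tangent, and $(K_{\bX}+\bD)\cdot C<0$. So $C$ can be contracted, and the new pair is dlt. We check that \eqref{cartier} persists. If $\nu=0$, the image of $C$ is not on the new boundary. If $\nu\geq1$, then $(K_{\bX}+\bD)\cdot C\geq-1$, so $z=0$. The Cartier divisor in \eqref{cartier} then descends by the contraction theorem, \cite[Theorem 3.25]{KM}.

After finitely many steps $N$ is nef. It is nonzero, since otherwise $V$ is regular on $\bX$, against Lemma \ref{noreg}. Let $P$ be its pull back to $X'$. Each step contracted an $N$-negative curve, so $P\leq N'$.

As in Hurwitz's bound for automorphisms of curves, a positive number of the form \eqref{42} is at least $1/42$. If some $N\cdot C$ is positive, then $P^2=N^2\geq1/42$. Otherwise all the numbers \eqref{42} vanish, which forces all $r_i\leq6$. Since $r_iN$ is Cartier at the corresponding point, we are in case b).
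\end{proof}

Let $E_j$ be the total transforms on $X'$ of the exceptional curves of the blow ups composing $\sigma$. By \eqref{hodge},
$$
P^2+\sum_j(P\cdot E_j)^2=(\sigma_*P)^2\leq\frac{(2K\cdot D)^2}{K^2}\leq\frac{4d^2}{K^2}<\frac1{42}.
$$
This excludes case a).

In case b), suppose that an exceptional curve $E$ has $P\cdot E>0$. Then $E$ is not in $D'$, so $P\cdot E\geq1/6$. As $P$ is nef, some $P\cdot E_j$ is at least $1/6$, which the inequality also excludes.

Hence $P$ is the pull back of a nonzero nef divisor on $X$ which is orthogonal to every component of $D$. The Hodge index theorem gives \eqref{SD}.

\section{Examples}

We use Hirzebruch's ball quotient $Q_0$, the $(\mathbb Z/5)^5$-covering of the quintic del Pezzo surface branched along its ten lines, \cite{Hi}. Its function field contains fifth roots of $x$, $1-x$, $y$, $1-y$, for suitable birational coordinates $x,y$ on the del Pezzo surface. So $Q_0$ maps onto $C_0\times C_0$, where $C_0$ is the curve $u^5=x(1-x)$ of genus two.

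\sub{6.1. Hurwitz components occur.} Let $Q$ be a compact ball quotient of dimension $n$ with a fibration onto a curve $C$ of positive genus, and let $F$ be the general fibre. The surface $Q_0$ is an example; for $n=3$ see \cite{De}.

Let $B\to C$ be a double covering, branched at $2s\geq2$ general points, of a connected \'etale covering of $C$ of degree $\ell$. The manifold $X=Q\times_CB$ has canonical divisor $K=K_0+R$, where $K_0$ is the pull back of $K_Q$ and $R$ is a sum of $2s$ fibres. Since $R^2=0$, we have $2(n+1)ch_2(\Omega_X)\equiv K_0^2$. Hence
$$
\delta=(K^2-K_0^2)\cdot K^{n-2}=4s\,K_F^{n-1}.
$$
The defect is independent of $\ell$, while the volume tends to infinity. A manifold has only finitely many dominant maps to a given manifold of general type, \cite{KO}, so the branch points give $2s$ moduli. Thus there are infinitely many Hurwitz components with this defect. The inequality of Theorem \ref{main}, 2), is optimal up to a factor of at most $2$.

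\sub{6.2. The exponent in Theorem \ref{surf}.} Let $A$ be the Jacobian of $C_0$, let $a:Q_0\to C_0\times C_0\to A$ be the resulting surjection, and let $H$ be very ample on $A$. Put
$$
\kappa=K_{Q_0}^2,\qquad\beta=K_{Q_0}\cdot a^*H,\qquad\theta=(a^*H)^2,
$$
and choose $c>0$ with $K_{Q_0}-c\,a^*H$ ample.

Let $Q_\ell\to Q_0$ be the pull back of the multiplication by $\ell$ on $A$. It is \'etale of degree $\ell^4$. It is connected when $\ell$ is prime to the index of $a_*\pi_1(Q_0)$ in $\pi_1(A)$, which we assume. Let $H_\ell$ be the pull back of $H$ under the second projection $Q_\ell\to A$. Then $\ell^2H_\ell$ is numerically the pull back of $a^*H$. So $H_\ell^2=\theta$ and $K_{Q_\ell}\cdot H_\ell=\beta\ell^2$.

Fix an integer $j>4\beta/c$. Let $X_\ell$ be the double covering of $Q_\ell$ branched along the pull back of a general member of $|2jH|$. It is smooth with ample canonical divisor, and
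$$
K^2=2(\kappa\ell^4+2\beta j\ell^2+\theta j^2),\qquad d=3c_2-K^2=2\beta j\ell^2+10\theta j^2.
$$
So $d\to\infty$ as $\ell\to\infty$, while $K^2/d^2$ tends to a positive limit. By \cite{KO} again, $X_\ell$ lies in a component of dimension $m\geq\dim|2jH|\geq j^2$.

A curve through a general point of $X_\ell$ is not contracted in $A$, so its canonical degree is at least $c\ell^2$. If Theorem \ref{main}, 2), held for $X_\ell$, we would have
$$
j^2c\,\ell^2\leq2d=4\beta j\ell^2+20\theta j^2.
$$
This is false for large $\ell$. The proof of Theorem \ref{surf} is complete.

\begin{thebibliography}{BCHM}
\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon, J. McKernan, {\it Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).
\bibitem[CV]{CV} E. Calabi, E. Vesentini, {\it On compact, locally symmetric K\"ahler manifolds}, Ann. of Math. 71 (1960).
\bibitem[Ca]{Ca} F. Catanese, {\it On the moduli spaces of surfaces of general type}, J. Differential Geom. 19 (1984), 483--515.
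\bibitem[CLSY]{CLSY} T. Collins, J. Lo, Y. Shi, S.-T. Yau, {\it Stability of the cotangent bundle on surfaces with ample canonical class}, arXiv:2610.04244.
\bibitem[De]{De} M. Deraux, {\it Forgetful maps between Deligne--Mostow ball quotients}, Geom. Dedicata 150 (2011).
\bibitem[GKKP]{GKKP} D. Greb, S. Kebekus, S. Kov\'acs, T. Peternell, {\it Differential forms on log canonical spaces}, Publ. Math. IH\'ES 114 (2011).
\bibitem[GT]{GT} H. Guenancia, B. Taji, {\it Orbifold stability and Miyaoka--Yau inequality for minimal pairs}, Geom. Topol. 26 (2022), 1435--1482.
\bibitem[Hi]{Hi} F. Hirzebruch, {\it Arrangements of lines and algebraic surfaces}, in Arithmetic and Geometry II, Progr. Math. 36, Birkh\"auser, 1983.
\bibitem[HL]{HL} D. Huybrechts, M. Lehn, {\it The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge Univ. Press, 2010.
\bibitem[KeM]{KeM} S. Keel, S. Mori, {\it Quotients by groupoids}, Ann. of Math. 145 (1997).
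\bibitem[Kl]{Kl} S. Kleiman, {\it The Picard scheme}, in Fundamental Algebraic Geometry, Math. Surveys Monogr. 123, Amer. Math. Soc., 2005.
\bibitem[KO]{KO} S. Kobayashi, T. Ochiai, {\it Meromorphic mappings onto compact complex spaces of general type}, Invent. Math. 31 (1975).
\bibitem[KM]{KM} J. Koll\'ar, S. Mori, {\it Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.
\bibitem[KS]{KS} {\it Kodaira--Spencer classes and stability of tangent bundle extensions}, preprint, arXiv:2612.09301.
\bibitem[La]{La} A. Langer, {\it Bogomolov's inequality for Higgs sheaves in positive characteristic}, Invent. Math. 199 (2015).
\bibitem[N]{N} N. Nakayama, {\it Zariski-decomposition and abundance}, MSJ Memoirs 14, 2004.
\bibitem[R1]{R1} I. Reider, {\it Geography and the number of moduli of surfaces of general type}, Asian J. Math. 9 (2005), 407--448.
\bibitem[R2]{R2} I. Reider, {\it Bridgeland stability conditions and the tangent bundle of surfaces of general type}, arXiv:2103.01068.
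\bibitem[Si]{Si} C. Simpson, {\it Constructing variations of Hodge structure using Yang--Mills theory and applications to uniformization}, J. Amer. Math. Soc. 1 (1988).
\bibitem[Siu1]{Siu1} Y.-T. Siu, {\it Effective very ampleness}, Invent. Math. 124 (1996).
\bibitem[Siu2]{Siu2} Y.-T. Siu, {\it Invariance of plurigenera}, Invent. Math. 134 (1998).
\bibitem[To]{To} B. Totaro, {\it The topology of smooth divisors and the arithmetic of abelian varieties}, Michigan Math. J. 48 (2000).
\bibitem[V]{V} E. Viehweg, {\it Quasi-projective moduli for polarized manifolds}, Springer, 1995.
\bibitem[Y]{Y} S.-T. Yau, {\it Calabi's conjecture and some new results in algebraic geometry}, Proc. Nat. Acad. Sci. USA 74 (1977).
\end{thebibliography}

\end{document}
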